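\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fB}{\mathfrak{B}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sp}{Sp}

\title{Irreducibility of Painlev\'e-type equations\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kawakami, Nakamura and Sakai found 22 Painlev\'e-type equations with 4-dimensional phase space, and wrote their Hamiltonians by means of the classical Painlev\'e Hamiltonians.
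We prove that all of them define new transcendents, and that the same is true in every dimension $2g\ge 4$.
The linear equation may have any rank, any indivisible spectral type, and any number of regular, unramified or ramified singular points.
For generic parameters, the symplectic form is the only differential invariant of a nontrivial isomonodromic deformation; that is, the Galois groupoid is as large as possible.
Consequently the general solution cannot be obtained from linear equations, abelian functions and algebraic differential equations of order less than $2g$.
The proof uses the WKB periods of the linear equation and needs no formula for the Hamiltonian.
\end{abstract}

\section{Introduction}
\subsection{Background}

Painlev\'e was looking for differential equations that define new functions.
Once an equation with the Painlev\'e property has been found, one must therefore show that it is \emph{irreducible}: its general solution should not be expressible through functions already known.
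For the first Painlev\'e equation this was established only in the late 1980s, by Nishioka \cite{Ni} and Umemura \cite{Um}.
The other five were treated afterwards by several authors; see \cite{NP} for a summary.

A stronger form of the question goes back to Drach.
It asks for all algebraic relations between the general solution and its derivatives with respect to the initial values.
These relations are encoded in the Galois groupoid of Malgrange \cite{Ma}.
Casale computed the groupoid of the first Painlev\'e equation \cite{Ca}, and Cantat and Loray that of the sixth \cite{CL}.
Further second order equations were reached through variational equations \cite{CW} and through specialization \cite{CD}.

Isomonodromic deformation \cite{JMU} produces equations with the Painlev\'e property in every even dimension.
Following Kawakami, Nakamura and Sakai \cite{KNS}, we call them Painlev\'e-type equations.
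These authors found 22 such equations in dimension four, and Kawakami enlarged the list to 40 by allowing ramified linear equations \cite{Kaw}.
Many of the Hamiltonians are sums of two classical Painlev\'e Hamiltonians and a coupling term.
The classification does not say whether the coupling creates new functions, or whether the equations can be solved in terms of the classical ones.

We answer this question for all dimensions at once.
The methods just mentioned depend on an explicit Hamiltonian, a particular solution, or the dynamics of the nonlinear monodromy.
None of these is available for a general spectral type, so we work with the linear equation itself.

\subsection{Linear equations and their phase spaces}

We consider systems of rank $m$
\begin{equation}\label{eq:lin}
\hbar\frac{dY}{dx}=A(x)Y
\end{equation}
with poles in a finite nonempty set $D\subset\C$ and no singularity at $\infty$.
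The parameter $\hbar$ only rescales the formal data.

At $u\in D$ put $z=x-u$.
The formal data at $u$ form a finite set of labels $i$.
Each label carries integers $p_i,\mu_i\ge1$, an exponent $\theta_i\in\C$, and a polynomial $q_i\in w_i^{-1}\C[w_i^{-1}]$ in the variable $w_i=z^{1/p_i}$.
The $p_i$ conjugates of $q_i$ are distinct, and $\sum p_i\mu_i=m$ at each pole.
If $q_i$ and $q_j$ are conjugate, we take them equal.
The pattern of coincidences among the $q_i$, together with the multiplicities $\mu_i$, is the spectral type.
We make two assumptions, in which $i$ runs over the labels of all poles.
\begin{itemize}
\item[(A1)] The spectral type is indivisible: $\gcd(\mu_i)=1$.
\item[(A2)] The Fuchs relation $\sum\mu_i\theta_i=0$ holds, and every linear relation with integer coefficients among the $\theta_i$ is a multiple of it.
\end{itemize}

Let $\widehat E=\bigoplus_i\C[[w_i]]^{\mu_i}$, a free $\C[[z]]$-module of rank $m$.
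Define $A^0$ and a space $\mathfrak v$ of perturbations by
\[
A^0dz=\bigoplus_i\Big(dq_i+\theta_i\frac{dw_i}{w_i}\Big),\qquad
\mathfrak v\,dz=\bigoplus_i\mathfrak{gl}_{\mu_i}(\C[[w_i]])\,dw_i .
\]
Let $\cO_u$ be the set of polar parts of the matrices $G(A^0+V)G^{-1}$, with $G\in\Aut\widehat E$ and $V\in\mathfrak v$.
It is a single coadjoint orbit (Section~\ref{sec:lax}).
In the unramified case it is the usual orbit of the Hukuhara--Turrittin--Levelt canonical form.
The phase space is the symplectic quotient
\[
M=\Big\{A=\sum_{u\in D}A_u\ \Big|\ A_u\in\cO_u,\ \sum_u\Res A_u=0\Big\}\Big/\mathrm{PGL}_m .
\]
We write $\omega$ for its symplectic form, and assume that $M$ is nonempty of dimension $2g\ge4$.
For $A\in M$, the system (\ref{eq:lin}) has exponential parts $q_i/\hbar$ and exponents $\theta_i/\hbar$, up to fixed half-integers in the ramified case.

Now let the poles $u$ and the $q_i$ depend algebraically on a point of a curve $T$, with coordinate $t$, while the $\theta_i$ stay fixed.
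We shrink $T$ so that the degrees of all differences of conjugates of the $q_i$ are constant.
The phase spaces form a family $\cM\to T$.
Isomonodromic deformation defines a rational vector field on $\cM$,
\[
\cD=\hbar\frac{d}{dt}=X_0+\hbar X_1+\hbar^2X_2+\cdots ,
\]
which is rational in $\hbar$ and preserves $\omega$.
This is the Painlev\'e-type equation, and $X_0$ is its autonomous limit.
Deformations induced by M\"obius transformations or by scalar twists have $X_0=0$.
We exclude such trivial deformations by assuming
\begin{itemize}
\item[(A3)] $X_0\neq0$.
\end{itemize}

\subsection{Irreducibility theorems}

Let $R_k\to\cM$ be the bundle of $k$-jets of symplectic charts $(M_t,p)\to(\C^{2g},0)$.
It is a principal bundle under the group $\Gamma_k$ of $k$-jets of symplectic maps fixing $0\in\C^{2g}$.
The flow of $\cD$ lifts to $R_k$.
A rational first integral of this lift is called a \emph{differential invariant}.

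\begin{thm}\label{thm:main}
Assume {\rm(A1)--(A3)}.
For all $\hbar\in\C$ outside a countable set, every differential invariant of the Painlev\'e-type equation, of any order $k$, is constant.
\end{thm}

In other words, the general solution and its derivatives with respect to the initial values satisfy no algebraic relations except those which say that the flow is symplectic.
In the language of \cite{Ma,CD}, the Galois groupoid is the full transversally symplectic groupoid.

Call a solution $\phi$ \emph{general} if its graph is Zariski dense in $\cM$.
Since there is no rational first integral, a very general initial value gives such a solution \cite{Bo}.

\begin{thm}\label{thm:irr}
Let $\hbar$ be as in Theorem~\ref{thm:main}, and let $\phi$ be a general solution.
For every differential field $K\supset\C(T)$, the transcendence degree of $K(\phi)$ over $K$ is $0$ or $2g$.
It is $2g$ if $K$ is reached from $\C(T)$ by finitely many differential field extensions, each of which is strongly normal or has transcendence degree less than $2g$.
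\end{thm}

Strongly normal extensions include those obtained by solving linear equations and by substituting integrals into abelian functions.
Thus $\phi$ is irreducible in the sense of Nishioka and Umemura.
It also remains so after adjoining finitely many solutions of Painlev\'e-type equations of smaller dimension.

\begin{rem}
Some genericity is necessary.
For example, the matrix Painlev\'e systems of \cite{KNS} split into two copies of a classical equation when $[P,Q]=0$.
We do not determine the exceptional parameters, and we do not classify special solutions.
\qed
\end{rem}

The idea of the proof is as follows.
The WKB periods of (\ref{eq:lin}) give $2g$ formal first integrals.
They serve as symplectic coordinates, and every differential invariant has constant coefficients in these coordinates.
The monodromy of the spectral curves then leaves two possibilities: either all invariants are constant, or the periods satisfy linear differential equations with rational coefficients.
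The second possibility is excluded by the Gamma function, which appears at a node of the spectral curve.

Several ingredients are known.
WKB periods are due to Voros \cite{Vo}.
Their role in isomonodromic deformation and in the limit $\hbar\to0$ is studied in \cite{Tk,Ar,Iw}.
We compute the Weber model with a ladder operator, as Takei does \cite{Ta}.
The surface containing the spectral curves is that of Kontsevich--Soibelman \cite{KS} and Rains \cite{Ra}.
The final dichotomy is an easy case of Cartan's classification of primitive pseudogroups, which also underlies \cite{Ca,CL}.

Section~\ref{sec:list} applies the theorems to the 4-dimensional equations.
Section~\ref{sec:iso} describes the deformation, the spectral curves and the periods.
Section~\ref{sec:der} contains the proofs of the theorems, and a local reduction is carried out in the appendix.

\section{List of 4-dimensional equations}\label{sec:list}

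The 22 systems of \cite{KNS} are the following.
\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|}
\hline
Garnier & $1{+}1{+}1{+}1{+}1$,\ \ $2{+}1{+}1{+}1$,\ \ $3{+}1{+}1$,\ \ $2{+}2{+}1$,\ \ $4{+}1$,\\
 & $3{+}2$,\ \ $5$,\ \ $\frac32{+}1{+}1{+}1$,\ \ $\frac52{+}1{+}1$\\ \hline
Fuji--Suzuki & $A_5,\ A_4,\ A_3$\\ \hline
Noumi--Yamada & $A_5,\ A_4$\\ \hline
Sasano & $D_6,\ D_5,\ D_4$\\ \hline
matrix Painlev\'e & VI,\ V,\ IV,\ III$(D_6)$,\ II\\ \hline
\end{tabular}
\end{center}

\begin{thm}\label{thm:22}
Take one of these systems and one of its independent variables.
Suppose that the free exponents, together with the fixed value of the other independent variable if there is one, are algebraically independent over $\mathbb Q$.
Then the conclusions of Theorems~\ref{thm:main} and~\ref{thm:irr} hold with $g=2$.
In particular, the general solution is algebraically independent of any finite collection of classical Painlev\'e transcendents.
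\end{thm}

\begin{proof}
We use the Lax pairs in \cite[Section 3]{KNS}.
A M\"obius transformation moves the poles into $\C$, and a twist by $\prod(x-u)^{c_u}$ achieves (A2).
Neither changes the nonlinear equation.
Each spectral type has a part equal to $1$, so (A1) holds.
The canonical variables are local coordinates on $M$, and a generically finite map does not affect the existence of nonconstant first integrals.

Division of the formal data by $\hbar$ amounts to rescaling $x$, the exponents, the times and the canonical variables by powers of $\hbar$.
The field $X_0$ is the Hamiltonian flow with frozen time, as in \cite{Nak}.
The Hamiltonians are nonconstant, so (A3) holds.

Theorem~\ref{thm:main} now gives the assertion for one algebraically independent set of parameters.
The equations are defined over $\mathbb Q$, and an automorphism of $\C$ carries this set to any other.
\end{proof}

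\begin{eg}
For the second matrix Painlev\'e system, multiply $Q$, $P$, $t$, $\theta$ by $\hbar^{-1/3}$, $\hbar^{-2/3}$, $\hbar^{-2/3}$, $\hbar^{-1}$.
The equation becomes
\[
\hbar\frac{dQ}{dt}=2P-Q^2-t,\qquad \hbar\frac{dP}{dt}=QP+PQ-\theta^\infty_1+\hbar ,
\]
and $X_0$ is given by the right-hand sides at $\hbar=0$.
\qed
\end{eg}

Theorems~\ref{thm:main} and~\ref{thm:irr} apply equally to the nontrivial deformations of the ramified spectral types in \cite{Kaw}, with $M$ as phase space.

\section{Isomonodromic deformation}\label{sec:iso}
\subsection{The Lax pair and the symplectic form}\label{sec:lax}

By Lemma~\ref{lem:local} of the appendix, a system whose polar part at $u$ lies in $\cO_u$ has a local reduction
\begin{equation}\label{eq:red}
G^{-1}(\hbar\partial_z-A)G=\hbar\tilde\partial-A^0-V,\qquad G\in\Aut\widehat E,\quad V\in\mathfrak v .
\end{equation}
On the block $i$, the operator $\tilde\partial$ is $w_i^{(p_i-1)/2}\circ\frac{d}{dz}\circ w_i^{-(p_i-1)/2}$.
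The reduction holds for $\hbar=0$ and for $\hbar$ outside a countable set.
When $\hbar\ne0$, a further gauge transformation in $\prod\mathrm{GL}_{\mu_i}(\C[[w_i]])$ removes $V$.
So all these systems are equivalent under $\Aut\widehat E$, and $\cO_u$ is one orbit.
The lemma also shows that the polar part of the system $\hbar\tilde\partial-A^0$ lies in $\cO_u$.

The isomonodromic deformation is given by
\begin{equation}\label{eq:lax}
\cD A=[B,A]+\hbar\,\partial_xB,\qquad
B=\sum_{u}\Big(G\big(\textstyle\bigoplus_i\dot q_i\big)G^{-1}-\dot uA\Big)_{-},
\end{equation}
where $\dot q_i$ is the $t$-derivative at fixed $w_i$, and $(\ )_-$ is the polar part at $u$.
The matrix $B$ is rational in $A$ and $\hbar$, and regular at $\hbar=0$.

\begin{lem}\label{lem:omega}
The flow of $\cD$ preserves $\omega$.
\end{lem}

\begin{proof}
Take $\hbar\neq 0$ generic, and put $\nabla=\hbar\partial_x-\operatorname{ad}A$.
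At each pole, a variation $\delta A$ tangent to $M_t$ has the form $\nabla\Xi$ with $\Xi\in\End\widehat E$.
Up to sign, the Kirillov--Kostant form is
\[
\omega(\delta_1,\delta_2)=\sum_u\Res_u\tr(\Xi_1\,\delta_2A)\,dx .
\]
Let $\delta_1,\delta_2$ be variations of a solution.
The operator $\mathbf D=\cD-\operatorname{ad}B$ commutes with $\nabla$, and $\mathbf D\,\delta A=\nabla\delta B$.
Hence $\mathbf D\Xi_1-\delta_1B$ is killed by $\nabla$, so it has zero residue pairing with $\delta_2A=\nabla\Xi_2$.
Therefore
\[
\cD\,\omega(\delta_1,\delta_2)=\sum_u\Res_u\tr(\delta_1B\,\delta_2A-\delta_1A\,\delta_2B)\,dx ,
\]
which vanishes by the residue theorem.
\end{proof}

\subsection{Spectral curves}

In this subsection $t$ is fixed.
Compactify $T^*\PP^1$, with coordinates $(x,y\,dx)$, to a ruled surface.
For each label $i$ consider the arcs
\[
x=u+w^{p_i},\qquad y\,dx=dq_i+\theta_i\frac{dw}{w}+v\,dw\qquad(v\in\C).
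\]
Blow up their common points until they separate.
The last exceptional curve contains an affine line $E_i$, and $(w,v)$ are analytic coordinates near $E_i$.

We obtain a smooth rational surface $X$.
Let $X^\circ$ be the union of $T^*(\PP^1\setminus D)$ and the lines $E_i$.
The form $dy\wedge dx=dv\wedge dw$ is symplectic on $X^\circ$.
The boundary $X\setminus X^\circ$ is connected, because the closures of the $E_i$ are ends of the tree of curves that we have constructed.
The boundary components and these closures generate $\Pic X$.

By (\ref{eq:red}) with $\hbar=0$, the curve $\det(y-A(x))=0$ extends to a compact curve $\Sigma\subset X^\circ$ with $\Sigma\cdot E_i=\mu_i$.
Moreover $A$ defines a torsion-free sheaf $L$ on $\Sigma$ whose direct image on $\PP^1$ is trivial.
All these curves are linearly equivalent.
Let $\fB$ be the set of members of their linear system that lie in $X^\circ$.
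Conversely, a member of $\fB$ with such a sheaf $L$ gives back a point of $M$.

\begin{prop}\label{prop:curves}\leavevmode
\begin{itemize}
\item[\rm(a)] $\fB$ is an affine space of dimension $g$.
Its members are integral of arithmetic genus $g$, and the general member is smooth.
At a smooth member, $\delta\mapsto\delta y\,dx$ identifies the tangent space of $\fB$ with $H^0(\Sigma,K_\Sigma)$.
\item[\rm(b)] Over the smooth members, $M$ is the complement of the theta divisor in the relative Picard variety of degree $g+m-1$.
This part is dense in $M$.
\item[\rm(c)] The monodromy group of the smooth members is Zariski dense in $\Sp H_1(\Sigma,\C)$.
In particular, a very general member has simple Jacobian.
\item[\rm(d)] Some member has one node and no other singular point.
\end{itemize}
\end{prop}

\begin{proof}
(a), (b).
Let $C$ be an irreducible component of a member, and put $\mu_i'=C\cdot E_i$.
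The residue theorem for $y\,dx$ on $C$ gives $\sum\mu_i'\theta_i=0$.
Since $0\le\mu'\le\mu$ and $\mu'\ne0$, assumptions (A1) and (A2) force $\mu'=\mu$.
So every member is integral.

Let $g'$ be the arithmetic genus.
We have $\cO_X(\Sigma)|_\Sigma=\omega_\Sigma$ and $H^1(X,\cO_X)=0$.
Hence $|\Sigma|$ has dimension $g'$ and cuts out the complete canonical system on $\Sigma$.
The fibres of $M\to\fB$ lie in compactified Jacobians of integral curves on a smooth surface, and these have dimension $g'$ \cite{AIK}.
Thus $g'\ge g\ge2$.
The sheaf $\omega_\Sigma$ is then globally generated \cite{Ha}, so $|\Sigma|$ defines a morphism $\Phi:X\to\PP^{g'}$.
By Bertini's theorem the general member is smooth.

The map $\Phi$ contracts the connected boundary to a point, and $\fB$ consists of the hyperplanes which miss this point.
So $\fB$ is an affine space.
The description of its tangent space is contraction with $dy\wedge dx$.

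A line bundle $L$ has trivial direct image exactly when it has degree $g'+m-1$ and lies off the theta divisor.
The part of $M$ over smooth curves therefore has dimension $2g'$, and the rest has smaller dimension.
Every $A$ is irreducible, so $M$ is smooth of pure dimension.
This gives $g'=g$ and (b).

(c), (d).
We first show that $H^1(\Sigma,\C)$ is an irreducible representation of the monodromy group.
Let $\mathcal T$ be a smooth compactification of the family of products $\Sigma\times\Sigma$.
Put $Z=\{(p,p')\in X\times X:\Phi(p)=\Phi(p')\}$.
Over the complement of $Z$, the family is an open subset of a $\PP^{g-2}$-bundle on $X\times X$.
So $\mathcal T$ is rational, and $H^2(\mathcal T,\C)$ is spanned by divisor classes.

On a general $\Sigma\times\Sigma$, these classes are combinations of classes from $X\times X$ and components of $Z\cap(\Sigma\times\Sigma)$.
As $\Phi|_\Sigma$ is the canonical map, the latter are the diagonal and possibly the graph of the hyperelliptic involution.
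All these correspondences act on $H^1(\Sigma)$ as scalars.
By Deligne's theorem of the fixed part, every monodromy invariant class on $\Sigma\times\Sigma$ comes from $\mathcal T$ \cite[4.1.1]{D1}.
So the commutant of the monodromy consists of scalars.
The representation is semisimple \cite[4.2.6]{D1}, hence irreducible.

Next let $\Delta\subset\fB$ be an irreducible hypersurface of singular curves.
Let $\tilde\Sigma$ be the normalization of its general member, of genus $\tilde g\le g-1$.
Let $R$ be the ramification divisor of $\tilde\Sigma\to X^\circ$.
Near a general point of $\Delta$ the curves can be normalized simultaneously.
Contraction with $dy\wedge dx$ then embeds the tangent space of $\Delta$ in $H^0(\tilde\Sigma,K-R)$.
Thus
\[
g-1\le h^0(K-R)\le\tilde g\le g-1 .
\]
It follows that $\tilde g=g-1\ge1$, and that $R=0$ because $K$ has no base points.
So the general member of $\Delta$ has exactly one node.
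The local monodromy around $\Delta$ is a transvection $\gamma\mapsto\gamma\pm\langle\gamma,\delta\rangle\delta$.

Since $\fB$ is simply connected, the conjugates of these transvections generate the monodromy group.
In particular some $\Delta$ exists, which proves (d).
A Lie subalgebra of $\mathfrak{sp}$ which acts irreducibly and is generated by maps $\gamma\mapsto\langle\gamma,\delta\rangle\delta$ is the whole of $\mathfrak{sp}$ \cite[5.11]{D2}.
This proves Zariski density.
If the very general Jacobian were not simple, a subgroup of finite index would preserve a proper subspace of $H^1$, which is now impossible.
\end{proof}

At $\hbar=0$, equation (\ref{eq:lax}) is an isospectral Lax equation.
It reglues $L$ near the points over $D$ by the exponential of a multiple of $\dot q_i-\dot uy$.
Hence $X_0$ is a translation invariant vector field on each Jacobian; see \cite{Gr}.
By (A3) and (c), its orbits are Zariski dense in a very general Jacobian.
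We will use this in the following form:
\begin{equation}\label{eq:dense}
\parbox{0.83\textwidth}{on a very general Jacobian, every $X_0$-invariant meromorphic function is constant, and every $X_0$-invariant meromorphic $1$-form is holomorphic.}
\end{equation}

\subsection{WKB periods}

Let $\mathbb F$ be the function field of the universal spectral curve over the variety of matrices $A$, taken before the quotient by $\mathrm{PGL}_m$.
The eigenvalue $y$ is simple.
So there are unique series $\mathbf v\in\mathbb F[[\hbar]]^m$ and $S=\sum\hbar^jS_j\in\mathbb F[[\hbar]]$ with
\[
\hbar\,\partial_x\mathbf v+S\mathbf v=A\mathbf v,\qquad S_0=y,
\]
such that the first entry of $\mathbf v$ is $1$.

Call a point of a smooth $\Sigma$ \emph{marked} if it is a ramification point of $x$ or lies over $D\cup\{\infty\}$.
Near any other point there is a normalization of $\mathbf v$ for which $\mathbf v$ and $S$ are holomorphic.
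A change of normalization adds to $S$ a term $\hbar\,\partial_x\log f$, where $f=f_0(1+O(\hbar))$.
This gives two facts away from the marked points.
The residue divisor of $S_1dx$ is the zero divisor of the first entry of a nonvanishing eigenvector.
The forms $S_jdx$ with $j\ge2$ have no residues.

Let $U$ be a small ball in the space of pairs $(t,\Sigma)$, over which $\Sigma$ is smooth and the marked points do not collide.
Let $J_U\to U$ be the relative Picard variety, with its compact fibres.
For a continuous family of cycles $\gamma$ avoiding the marked points, put
\[
\Pi_\gamma=\oint_\gamma S\,dx=Z_\gamma+\hbar\,\vartheta_\gamma+\sum_{j\ge2}\hbar^j\Pi_{\gamma,j}.
\]

\begin{lem}\label{lem:per}\leavevmode
\begin{itemize}
\item[\rm(a)] $\cD\Pi_\gamma=0$.
\item[\rm(b)] $Z_\gamma$ is a holomorphic function on $U$.
The form $d\vartheta_\gamma$ and the functions $\Pi_{\gamma,j}$ are meromorphic on $J_U$.
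\item[\rm(c)] Along a loop of class $\lambda\in H_1(\Sigma,\mathbb Z)$ in a fibre of $J_U$, the function $\vartheta_\gamma$ changes by $\pm2\pi i\langle\gamma,\lambda\rangle$, with a universal sign.
\end{itemize}
\end{lem}

\begin{proof}
(a) Use the $m$ conjugates of $\mathbf v$ as a gauge transformation.
It turns $A$ into the diagonal matrix of the conjugates of $S$.
In this gauge a diagonal entry of (\ref{eq:lax}) reads $\cD S=\hbar\,\partial_x\tilde B$, with $\tilde B\in\mathbb F[[\hbar]]$.

(b) The forms $S_jdx$ for $j\ge2$, and the derivatives of $S_1dx$ with respect to parameters, have residues only at marked points.
Modulo exact forms they are therefore combinations of differentials that depend only on $(t,\Sigma)$, with coefficients rational in $A$.
Conjugating $A$ amounts to changing the normalization of $\mathbf v$, and this changes the forms in question by exact forms.
So their periods descend to meromorphic functions on $J_U$.

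(c) Up to a fixed twist, the eigenvector bundle is $L$.
As $L$ runs along the loop, the poles of $S_1dx$ therefore trace a cycle of class $\pm\lambda$ on $\Sigma$.
Each crossing of $\gamma$ contributes $\pm2\pi i$.
\end{proof}

\section{Derivation of the theorems}\label{sec:der}

Let $\mathbb M$ be the field of meromorphic functions on $J_U$.
Put $\mathbb L=\mathbb M((\hbar))$ and $\kk=\C((\hbar))$.
The field $\mathbb L$ contains the field $\kk(\cM)$ of rational functions on $\cM$ with coefficients in $\kk$.
The derivation $\cD$ acts on $\mathbb L$.

\subsection{Formal first integrals}

Choose a symplectic basis $\alpha_1,\dots,\alpha_g,\beta_1,\dots,\beta_g$ of cycles.
By Proposition~\ref{prop:curves}(a), the functions $t$ and $a_i=Z_{\alpha_i}$ are local coordinates on $U$.
The terms of order $\hbar$ in Lemma~\ref{lem:per}(a) give
\begin{equation}\label{eq:whitham}
X_1Z_\gamma+X_0\vartheta_\gamma=0 .
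\end{equation}

\begin{prop}\label{prop:const}
If $f\in\mathbb L$ and $\cD f=0$, then $f\in\kk$.
\end{prop}

\begin{proof}
We may assume $f=f_0+\hbar f_1+\cdots$.
Then $X_0f_0=0$, so $f_0$ is a function of $(t,a)$ by (\ref{eq:dense}).
Put $c_i=\partial f_0/\partial a_i$.
The next equation is $X_0f_1+X_1f_0=0$.
By (\ref{eq:whitham}) and $X_1t=1$, it can be written
\[
X_0h=-\frac{\partial f_0}{\partial t},\qquad h=f_1-\sum_ic_i\vartheta_{\alpha_i}.
\]
Restrict to a very general fibre of $J_U$.
There $X_0h$ is constant, so $dh$ is an $X_0$-invariant meromorphic $1$-form.
By (\ref{eq:dense}) it is holomorphic.
Its $\alpha$-periods vanish by Lemma~\ref{lem:per}(c), hence $dh=0$.
Its $\beta$-periods are $\pm2\pi i\,c_j$, hence every $c_j$ vanishes.
Finally $\partial f_0/\partial t=-X_0h=0$.

So $f_0$ is constant.
Subtract it, divide by $\hbar$, and repeat.
\end{proof}

Apply this to a small loop $\gamma$ around a marked point.
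By Lemma~\ref{lem:per} its period lies in $\mathbb L$, so it is constant.
Hence $d\Pi_\gamma$ depends only on the class of $\gamma$ in $H_1(\Sigma,\mathbb Z)$.
From now on $d$ denotes the differential at fixed $t$.

\begin{prop}\label{prop:chart}
The $2g$ forms $d\Pi_{\alpha_i},d\Pi_{\beta_i}$ are linearly independent over $\mathbb L$, and
\[
\omega=c\sum_id\Pi_{\alpha_i}\wedge d\Pi_{\beta_i}\qquad\text{for some }c\in\kk^\times .
\]
\end{prop}

\begin{proof}
We have $d\Pi_{\alpha_i}=da_i+O(\hbar)$.
With $\tau_{ij}=\partial Z_{\beta_i}/\partial a_j$,
\[
d\Pi_{\beta_i}-\sum_j\tau_{ij}\,d\Pi_{\alpha_j}=\hbar\,\eta_i+O(\hbar^2),\qquad
\eta_i=d\vartheta_{\beta_i}-\sum_j\tau_{ij}\,d\vartheta_{\alpha_j}.
\]
By (\ref{eq:whitham}), $\eta_i(X_0)=-\partial Z_{\beta_i}/\partial t$, which is constant on the fibres of $J_U$.
So the restriction of $\eta_i$ to a very general fibre is holomorphic.
Its $\alpha$-periods are $\pm2\pi i\,\delta_{ij}$.
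These restrictions therefore form a basis of the holomorphic forms, and independence follows.

Both $\omega$ and the $d\Pi_\gamma$ are invariant under $\cD$.
By Proposition~\ref{prop:const}, the components of $\omega$ in this coframe lie in $\kk$.
Continuation along a loop in the space of smooth spectral curves fixes $\omega$, and acts on the $d\Pi_\gamma$ by the monodromy.
By Proposition~\ref{prop:curves}(c), $\omega$ is a multiple of the standard form.
\end{proof}

\subsection{Calculation at a node}\label{sec:node}

Fix a general $t$.
Take a spectral curve $\Sigma_0$ with one node, and a line bundle $L_0$ on it whose direct image is trivial.
The relative Picard scheme is smooth.
So there is a holomorphic arc $b\mapsto A(x;b)$ through this point whose spectral curves $\Sigma_b$ cross the discriminant transversally at $b=0$.
We can choose the arc so that it avoids any given proper subvariety of $M_t$ for small $b\neq0$.

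Let $b$ vary in a sector.
Since $\Sigma_0$ is irreducible, there is a cycle $\gamma$ on $\Sigma_b$ which passes once through the neck near the node.

\begin{prop}\label{prop:node}
The series $\partial_b^2\Pi_\gamma$ satisfies no nontrivial homogeneous linear differential equation in $b$ with coefficients in $\C\{b\}[[\hbar]]$.
\end{prop}

\begin{proof}
\emph{Step 1: a local operator.}
Centre the coordinates $(x,y)$ at the node.
If the node lies on $E_i$, use $(w,v)$ in their place, together with the $i$-th block of (\ref{eq:red}) without its scalar part.
Split off, formally in $\hbar$, the block of the eigenvalues which tend to $0$.
This block has a cyclic vector, because $L_0$ is invertible.

We obtain an operator $P$, polynomial in $\hbar\partial_x$, with coefficients in $\C\{x,b\}[[\hbar]]$.
Its symbol $F(x,y,b)$ at $\hbar=0$ is a local equation of $\Sigma_b$, and $F_b\ne0$ at the origin.
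Let $S^P$ be the WKB exponent of $P$.
It differs from $S$ by a logarithmic derivative and a term independent of $b$.
Hence $\partial_b^2\Pi_\gamma$ is the integral of $\partial_b^2S^P\,dx$ across the neck, up to a series whose coefficients are bounded as $b\to0$.
Here and below $\partial_b$ is taken at fixed $x$.

\emph{Step 2: scaling.}
Let $n\ge1$ be the larger of the orders of contact of the two branches of $\Sigma_0$ with the line $x=0$, and put $r=n+1$.
Give $x,y,b,\hbar$ the weights $n,1,r,r$.
After rescaling $b$ and $P$, the part of $F$ of lowest weight is $F^0=\ell_1\ell_2-b$, where
\[
(\ell_1,\ell_2)=
\begin{cases}
\Big(y-\lambda_1x,\ \dfrac{y-\lambda_2x}{\lambda_1-\lambda_2}\Big)&(n=1),\\[8pt]
(y,\ x-\lambda y^n),\quad\lambda\ne0&(n>1).
\end{cases}
\]
Replacing $y$ by $\hbar\partial_x$ gives operators with $[\hat\ell_1,\hat\ell_2]=\hbar$.
The part of $P$ of lowest weight is $\hat\ell_1\hat\ell_2-b-c_0\hbar$, for some constant $c_0$.

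Let $S^0$ be the WKB exponent of the model operator $\hat\ell_1\hat\ell_2-b$.
Choose a path on the curve $\ell_1\ell_2=b$ which joins its two ends, avoids the zeros of $F_y^0$, and is eventually radial in $x$.
Put
\[
W(b,\hbar)=\int\partial_b^2S^0\,dx,\qquad W(b+c_0\hbar,\hbar)=\sum_{j\ge0}e_j\hbar^jb^{-j-1}.
\]
The estimate below shows that the integrals converge, and homogeneity gives the form of the expansion.

By the WKB recursion, $\partial_b^2S^P_j$ is a holomorphic function of $(x,y)$ divided by a power of $F_y$.
Its terms have weight at least $1-(j+2)r$.
Its part of exactly this weight is the same quantity for the lowest part of $P$.

Transport the chosen path to $\Sigma_b$ by scaling, and stop it at a small fixed value of $|x|$.
Put $\nu=|x|^{1/n}+|y|+|b|^{1/r}$.
The polynomial $F_y^0$ does not vanish on either branch of $\ell_1\ell_2=0$ outside the origin.
So $|F_y|\ge\mathrm{const}\cdot\nu^n$ along the path.
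Towards its two ends we get
\[
|\partial_b^2S^P_j\,dx|\le C_j\,\nu^{-(j+1)r}\,\frac{d\nu}{\nu}.
\]
By dominated convergence, the coefficient of $\hbar^j$ in $\partial_b^2\Pi_\gamma$ is
\begin{equation}\label{eq:asym}
\big(e_j+o(1)\big)\,b^{-j-1}\qquad(b\to0).
\end{equation}
This holds uniformly in the sector, so by Cauchy's formula it may be differentiated in $b$.

\emph{Step 3: the model.}
Let $\psi$ be a WKB solution of $\hat\ell_1\hat\ell_2\psi=b\psi$.
Then $\psi_1=\hat\ell_2\psi$ solves the same equation with $b+\hbar$ in place of $b$.
Hence
\[
S^0(b+\hbar)-S^0(b)=\hbar\,\partial_x\log\chi,\qquad\chi=\psi_1/\psi .
\]
At the end where $\ell_2\to\infty$ we have $\chi=\ell_2+O(\hbar)$.
By counting weights, every coefficient of $\partial_b^2\log\chi$ tends to $0$ there.

At the other end, use $\hat\ell_1\psi_1=b\psi$ to write $\chi=b/\chi_1$, where $\chi_1=\hat\ell_1\psi_1/\psi_1=\ell_1+O(\hbar)$.
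The same count applies to $\chi_1$, so $\partial_b^2\log\chi$ tends to $-1/b^2$.
Therefore
\[
W(b+\hbar,\hbar)-W(b,\hbar)=\pm\hbar/b^2 .
\]
Thus $W(b,1)$ is, up to sign, the asymptotic series of $(\log\Gamma)''(b)$.
Its Borel transform is $\pm\xi/(1-e^{-\xi})$, which has infinitely many poles.
The Borel transform preserves the property of satisfying a linear differential equation with polynomial coefficients.
So $W(b,1)$ satisfies no such equation, and neither does $W(b+c_0,1)$.

\emph{Step 4: conclusion.}
Suppose that $\sum_iC_i(b,\hbar)\,\partial_b^{i+2}\Pi_\gamma=0$, with the $C_i\in\C\{b\}[[\hbar]]$ not all zero.
Let $s=\min_i(\operatorname{ord}C_i-i)$, where $\operatorname{ord}$ is the total order in $(b,\hbar)$.
Let $C_i^0$ be the homogeneous part of $C_i$ of degree $s+i$.
In the coefficient of $\hbar^N$, take the terms of size $b^{s-N-1}$ by means of (\ref{eq:asym}).
Doing this for every $N$ gives
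\[
\sum_iC_i^0(b,\hbar)\,\partial_b^iW(b+c_0\hbar,\hbar)=0 .
\]
By homogeneity we may put $\hbar=1$.
This contradicts Step 3.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

It is enough to show that every differential invariant $F\in\kk(R_k)$ lies in $\kk$.
Indeed, the existence of a nonconstant invariant of given order and bounded degree is a constructible condition on $\hbar$.
If it held for infinitely many $\hbar$, there would be such an invariant over a finite extension of $\C(\hbar)$.
Taking symmetric functions of its conjugates would give one over $\C(\hbar)\subset\kk$.
So each of these countably many conditions holds for only finitely many $\hbar$.

We may assume $k\ge2$.
By Proposition~\ref{prop:chart}, the functions $\Pi_{\alpha_i}$ and $c\,\Pi_{\beta_i}$ form a symplectic chart.
Centre this chart at the variable point and take its $k$-jet.
Only derivatives of the periods enter, so we obtain a point $\sigma\in R_k(\mathbb L)$.
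It is invariant under $\cD$ by Lemma~\ref{lem:per}(a).

For a differential invariant $F$, consider the rational function
\[
f_F(\kappa)=F(\kappa\sigma)\qquad(\kappa\in\Gamma_k).
\]
It has coefficients in $\mathbb L$ and is killed by $\cD$.
By Proposition~\ref{prop:const} it belongs to $\kk(\Gamma_k)$.

The functions $f_F$ form a subfield of $\kk(\Gamma_k)$.
This subfield is stable under left translations, since the action of $\Gamma_k$ on $R_k$ commutes with the flow.
It therefore defines an equivariant map from $\Gamma_k$ onto a homogeneous space.
So it equals $\kk(\Gamma_k/H)$ for a closed subgroup $H$.

Continuation along a loop of spectral curves fixes $F$, and replaces $\sigma$ by $\rho\sigma$, where $\rho$ is the linear monodromy.
Hence $f_F(\kappa\rho)=f_F(\kappa)$.
By Proposition~\ref{prop:curves}(c), $H$ contains $\Sp_{2g}$.

The Lie algebra of $\Gamma_k$ is $\mathsf S^2\oplus\mathsf S^3\oplus\dots\oplus\mathsf S^{k+1}$, where $\mathsf S^j$ consists of the homogeneous Hamiltonians of degree $j$.
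The summands are pairwise non-isomorphic irreducible representations of $\Sp_{2g}$.
So $\operatorname{Lie}H$ is a sum of some of them.
The bracket $\{\mathsf S^3,\mathsf S^j\}$ is nonzero, and hence equal to $\mathsf S^{j+1}$.
Consequently, if $\operatorname{Lie}H$ contains $\mathsf S^3$, then $H=\Gamma_k$ and every $F$ is constant.

Suppose that $\operatorname{Lie}H$ does not contain $\mathsf S^3$.
Then the image of $H$ in $\Gamma_2$ is $\Sp_{2g}$.
So the $f_F$ include all rational functions on $\Gamma_2/\Sp_{2g}$.
This gives an equivariant rational map $R_k\to\Gamma_2/\Sp_{2g}$, defined over $\kk$, which sends $\sigma$ to the base point.
Hence the $2$-jet of $\sigma$, taken modulo linear maps, is defined over $\kk(\cM)$.

Equivalently, the affine connection for which the forms $d\Pi_\gamma$ are parallel has its Christoffel symbols in $\kk(\cM)$.
Choose the arc of Section~\ref{sec:node} so that the denominators of these symbols do not vanish identically on it.
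Along the arc, $d\Pi_\gamma$ satisfies a first order linear system of rank $2g$ over the fraction field of $\C\{b\}[[\hbar]]$.
The successive derivatives of $\partial_b\Pi_\gamma$ are then linear combinations of its $2g$ components over this field.
So $\partial_b^2\Pi_\gamma$ satisfies a nontrivial linear differential equation with coefficients in $\C\{b\}[[\hbar]]$.
This contradicts Proposition~\ref{prop:node}, and the theorem is proved.
\qed

\subsection{Proof of Theorem~\ref{thm:irr}}

We may assume that $K$ is algebraically closed.
Let $Y$ be the smallest $K$-subvariety of the phase space that contains $\phi$.
Suppose that its dimension $e$ satisfies $0<e<2g$.
The variety $Y$ is invariant under the equation, and is defined over a finitely generated extension $K_0$ of $\C(T)$.

Consider the bundle over $\cM$ of $k$-jets of $e$-dimensional submanifolds of the fibres $M_t$.
Let $Y_k$ be the Zariski closure over $\C$ of the jet of $Y$ at $\phi$.
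It is invariant under the lifted flow, and it dominates $\cM$ because $\phi$ is general.
The jet has coordinates in $K_0(\phi)$.
So the general fibre of $Y_k$ has dimension at most $\operatorname{tr.deg}K_0/\C(T)$, a bound independent of $k$.

Read this fibre in a chart belonging to $R_k$.
Its Chow coordinates are differential invariants, hence constant by Theorem~\ref{thm:main}.
So the fibre is stable under $\Gamma_k$.

On the other hand, every orbit of $\Gamma_k$ on such jets has dimension at least $k$.
To see this, choose a linear form $\ell$ which is nonzero on the tangent space of the submanifold, and whose Hamiltonian vector $X_\ell$ is not in that space.
This is possible because $0<e<2g$.
The Hamiltonian fields $\ell^jX_\ell$, for $1\le j\le k$, are independent modulo the stabilizer of the jet.
For large $k$ we have a contradiction.
This proves the first assertion.

For the second, suppose that $\phi$ has transcendence degree $2g$ over $K$, and let $K'$ be the next field in the tower.
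If $\operatorname{tr.deg}K'/K<2g$, then $\phi$ is not algebraic over $K'$.
By the first assertion it still has degree $2g$.

If $K'/K$ is strongly normal, choose a conjugate $K''$ of $K'$ which is algebraically independent of $K'(\phi)$ over $K$.
Then $\phi$ has degree $2g$ over $K''$.
By strong normality, $K'K''$ is generated over $K''$ by finitely many constants.
Adjoin them one at a time and apply the previous case.
We find that $\phi$ has degree $2g$ over $K'K''$, and therefore over $K'$.
\qed

\appendix
\section{Reduction at a singular point}

We use the $\C[[z]]$-basis of $\widehat E$ formed by the powers $w_i^j$, $0\le j<p_i$, and let $\partial_z$ act on coordinates in this basis.
Let $N$ multiply $w_i^j$ by $\big(j-\frac{p_i-1}{2}\big)/p_i$.
Then $\tilde\partial=\partial_z+N/z$.

\begin{lem}\label{lem:local}
Let $A\in A^0+\mathfrak v+\C\,N/z+\End\widehat E$.
For $\hbar=0$, and for $\hbar$ outside a countable set, there are $G\in\Aut\widehat E$ and $V\in\mathfrak v$ such that
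\[
G^{-1}(\hbar\tilde\partial-A)G=\hbar\tilde\partial-A^0-V .
\]
Each jet of $G$ and $V$ is rational in $\hbar$ and regular at $\hbar=0$.
If $A$ converges and depends holomorphically on parameters, then so do the Taylor coefficients of $G$ and $V$ in $\hbar$.
\end{lem}

\begin{proof}
Let $p=\operatorname{lcm}(p_i)$ and $w=z^{1/p}$.
Let $\Lambda$ be the direct sum of copies of $\C[[w]]^{\mu_i}$, one for each conjugate of each label $i$.
Then $\widehat E$ is the Galois invariant part of $\Lambda$, and
\[
w^{p-1}\Lambda\subset\widehat E\otimes\C[[w]]\subset\Lambda .
\]
It follows that both $(\End\widehat E)\,dz$ and $\mathfrak v\,dz$ lie in $(\End\Lambda)\,dw$.

On $\Lambda$, the operators $A^0$ and $\tilde\partial$ are diagonal.
The operator $N$ is a constant circulant matrix on the conjugates of each label.
Its diagonal entries vanish, because its eigenvalues have mean zero.
So $N$ only connects conjugate branches, and these have different exponential parts.

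For two such branches, the corresponding entries of $A^0dz$ differ by a form with a pole of order at least $2$ in $w$.
A gauge transformation in $1+w\End\Lambda$ therefore removes the term $N\,dz/z$, and creates only holomorphic terms.

The holomorphic off-diagonal blocks are then removed order by order, as in the usual block diagonalization; see \cite[Section 1.2]{KNS}.
Between branches with different exponential parts, we divide by the leading coefficient of their difference.
Between branches with the same exponential part, we divide by numbers $(\theta_i-\theta_j)p/p_i-l\hbar$ with $l\ge1$.
These are nonzero at $\hbar=0$ by (A2).

Each step is Galois equivariant.
Hence $G$ preserves $\widehat E$, and the remaining diagonal blocks define an element of $\mathfrak v$.

At $\hbar=0$ the reduction is the decomposition by spectral projectors, which converges.
Each higher Taylor coefficient in $\hbar$ is obtained from the earlier ones by solving a Sylvester equation with convergent coefficients.
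This proves the last assertion.
\end{proof}

Since $\hbar\partial_z-A=\hbar\tilde\partial-(A+\hbar N/z)$, the lemma gives (\ref{eq:red}).
Applied with $\hbar=0$, it also shows that $A^0+\varepsilon N/z$ has polar part in $\cO_u$ for every $\varepsilon$.

\end{document}
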